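\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\keywords{Unique product property, congruence subgroup, uniform pro-$p$ group, small cancellation group, Promislow group}

\title[Congruence subgroups without unique products]{Congruence subgroups and uniform pro-$p$ groups without unique products}
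\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using a pair of relations in two generators, we prove that no subgroup of
finite index of $\SL(n,\Z)$, $n\geq4$, has the unique product property. The
same relations are solved in every open subgroup of $\SL(2,\Z_p)$. This
disproves, for every prime $p$, the conjecture of Craig and Linnell that
uniform pro-$p$ groups have unique products. As a further application we
obtain torsion-free $C'(\lambda)$ groups without unique products for every
$\lambda>0$, which answers a question of Ivanov.
\end{abstract}

\maketitle

\section*{Introduction}

The classical tool for studying units and zero divisors in group rings is the
unique product property. A group $G$ has this property if, whenever $A$ and $B$
are finite non-empty subsets of $G$, some element of $G$ has exactly one
expression
\[
ab,\quad a\in A,\ b\in B.
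\]
The group algebras of such a group are domains and have only trivial units,
see~\cite{Passman}.

Rips and Segev~\cite{RS} constructed the first torsion-free groups without
unique products. Promislow~\cite{Promislow} then showed that the Bieberbach
group
\[
P=\langle x,y\mid x^{-1}y^2x=y^{-2},\ y^{-1}x^2y=x^{-2}\rangle
\]
is another example, and Gardam~\cite{Gardam} used $P$ to disprove the unit
conjecture.

The property is often recovered after passing to a subgroup of finite index.
This happens for virtually polycyclic groups and for fundamental groups of
hyperbolic manifolds of finite volume, see for example~\cite{Bowditch,KR}. In
the other direction, Gruber, Martin and Steenbock~\cite{GMS} found torsion-free
hyperbolic groups in which no subgroup up to a given index has unique products.
Recently Bengi and Wise~\cite{BW} constructed residually finite groups in which
no subgroup of finite index has them.

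For linear groups the problem leads to congruence subgroups. Craig and
Linnell~\cite{CL} conjectured that every uniform pro-$p$ group has the unique
product property, and proved this for those without non-abelian free subgroups.
The conjecture would imply that every finitely generated linear group in
characteristic zero virtually has unique products, and hence virtually
satisfies the unit conjecture. The corresponding statement for zero divisors
over $\mathbb{C}$ was proved by Farkas and Linnell~\cite{FL}. The natural test
case is $\SL(n,\Z)$ with $n\geq3$, whose subgroups of finite index are not left
orderable by a theorem of Witte~\cite{Witte}.

In this paper we disprove the conjecture of Craig and Linnell for every prime
(Theorem~\ref{thm:padic}). Our main result, Theorem~\ref{thm:main}, shows that
its consequence for linear groups also fails: \emph{for $n\geq4$, no subgroup
of finite index of $\SL(n,\Z)$ has the unique product property}.

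Our approach resembles a strategy of Acri, Lutowski and Vendramin~\cite{ALV}. To show that
the structure group of a solution to the Yang--Baxter equation has no unique
products, they represent it by integer matrices and look for two matrices
satisfying the relations of $P$. Once the holonomy parts of these matrices are
fixed, the relations become a linear problem over $\Z$. The group $P$ does not
embed in a principal congruence subgroup of level at least three, so we need a
different pair of relations. We use
\[
ut^{n_1}ut^{n_2}\cdots ut^{n_k}=1,\qquad
ut^{-m_1}ut^{-m_2}\cdots ut^{-m_l}=1,
\]
where the positive exponents are among the unknowns. We take for $t$ a
transvection and for $u$ a companion matrix, as in hypergeometric
groups~\cite{BH}. Once the trajectories of a vector under four words are fixed,
the remaining unknown entry of $u$ is found from linear congruences. Bounded
generation then produces the two relations. For other subgroups of finite index
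of $\SL(n,\Z)$ with two generators, see Meiri~\cite{Meiri}.

Section~\ref{preliminaries} collects the facts we need on congruence subgroups.
In Section~\ref{pairs} we show that the two relations exclude unique products,
and we apply this to a question of Ivanov on small cancellation groups.
Section~\ref{uniform} deals with uniform pro-$p$ groups. In
Section~\ref{monoids} we give a criterion for a monoid of integer matrices to
be a group. This criterion is used in Section~\ref{finding} to prove the main
theorem.

\section{Preliminaries}
\label{preliminaries}

\subsection{Congruence subgroups}

We write $\Gamma_n(q)$ for the kernel of the map $\SL(n,\Z)\to\SL(n,\Z/q)$, and
$I$ for the identity matrix. For $i\ne j$, the matrix $E_{ij}(a)$ is obtained
from $I$ by placing $a$ in position $(i,j)$.

Two deep results will be used. The first is the congruence subgroup property:

\begin{thm}
\label{thm:CSP}
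If $n\geq3$, every subgroup of finite index of $\SL(n,\Z)$ contains
$\Gamma_n(q)$ for some $q\geq1$.
\end{thm}

\begin{proof}
See~\cite{BLS} or~\cite{Mennicke}.
\end{proof}

The second is the bounded generation theorem of Carter and Keller~\cite{CK}, in
the version for ideals due to Carter, Keller and Paige:

\begin{thm}
\label{thm:BG}
Let $n\geq3$ and $m\geq1$. There exists $r$ such that the products of at most
$r$ matrices $E_{ij}(a)$ with $a\in m\Z$ form a subgroup of finite index of
$\SL(n,\Z)$.
\end{thm}

\begin{proof}
See~\cite[Section 3]{Morris}.
\end{proof}

The next lemma explains why the Promislow group is of no use here:

\begin{lem}
If $q\geq3$, no non-trivial element of $\Gamma_n(q)$ is conjugate in
$\Gamma_n(q)$ to its inverse. In particular, $P$ does not embed in
$\Gamma_n(q)$.
\end{lem}

\begin{proof}
Write the element as $z=I+mX$, where $q\mid m$ and the entries of $X$ have no
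common factor. Modulo $mq$, every conjugate of $z$ is congruent to $z$, and
$z^{-1}$ is congruent to $I-mX$. If these agree, then $q$ divides $2$.
\end{proof}

\subsection{Transvections}

For a vector $w$ and a linear form $\chi$, let $w\otimes\chi$ be the map
$x\mapsto\chi(x)w$. The \emph{content} $\cont(\xi)$ of an element $\xi$ of
$\bigwedge^k\Z^n$ is the greatest common divisor of its coordinates. A vector
is \emph{primitive} if its content is one.

\begin{notation}
For a primitive vector $w\in\Z^n$ and $m\geq1$, we put
\[
U_w(m)=\{I+m\,w\otimes\chi:\chi\in\operatorname{Hom}(\Z^n,\Z),\ \chi(w)=0\}.
\]
\end{notation}

This is a subgroup of $\SL(n,\Z)$, in which multiplication corresponds to
addition of the forms $\chi$. For $h\in\SL(n,\Z)$ and $x\in\Z^n$ we have
\begin{equation}
\label{eq:U}
U_w(m)h=hU_{h^{-1}w}(m),\qquad U_w(m)x=x+m\cont(x\wedge w)\Z w.
\end{equation}
The second formula is seen by extending $w$ to a basis of $\Z^n$.

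\section{Balanced pairs}
\label{pairs}

\begin{defn}
A pair $(t,u)$ of non-trivial elements of a group is \emph{balanced} if there
are $k,l\geq1$ and positive integers $n_i$, $m_j$ such that
\begin{equation}
\label{eq:B}
ut^{n_1}\cdots ut^{n_k}=1\quad\text{and}\quad ut^{-m_1}\cdots ut^{-m_l}=1.
\tag{B}
\end{equation}
\end{defn}

Sets made of runs of powers of one element already appear in~\cite{RS}.
Steenbock~\cite{Steenbock} describes them by labelled graphs, and Lee and
Miasnikov~\cite[Section 9]{LM} deduce the failure of unique products from
conditions on links in random graphs. In our case two cycles are enough:

\begin{pro}
\label{pro:criterion}
A group that contains a balanced pair does not have the unique product
property.
\end{pro}

\begin{proof}
Spell the first word of~\eqref{eq:B} in the letters $u,t$ and the second in the
letters $u,t^{-1}$. Let $A$ and $C$ be the sets of elements represented by
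their prefixes. Both words represent the identity, so we may read them
cyclically. In neither of them are two letters $u$ adjacent.

If $a\in A$ lies between the letters $x$ and $y$, then $ax^{-1}$ and $ay$
belong to $A$. Hence the set $\{g:ag\in A\}$ contains one of
\[
\{t^{-1},t\},\qquad\{t^{-1},u\},\qquad\{u^{-1},t\}.
\]
In the same way, for $c\in C$ the set $\{g:cg\in C\}$ contains one of
\[
\{t,t^{-1}\},\qquad\{t,u\},\qquad\{u^{-1},t^{-1}\}.
\]
Each set in the first list meets each set in the second. Thus for all $a\in A$
and $c\in C$ there is $g\ne1$ with $ag\in A$ and $cg\in C$. Since
$ac^{-1}=(ag)(cg)^{-1}$, the sets $A$ and $C^{-1}$ have no unique product.
\end{proof}

For $\eps\in\{1,-1\}$, let $S_\eps(t,u)$ be the monoid generated by $t^\eps$
and $ut^\eps$.

\begin{lem}
\label{lem:monoid}
Let $t$ and $u$ be non-trivial elements of a group. If $S_\eps(t,u)$ is a group
for both values of $\eps$, then $(t,u)$ is balanced.
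\end{lem}

\begin{proof}
Write $(ut^\eps)^{-1}$ as a positive word in $t^\eps$ and $ut^\eps$, and
multiply it on the left by $ut^\eps$.
\end{proof}

\subsection{Applications to small cancellation groups}

Ivanov asked whether a torsion-free group satisfying the small cancellation
condition $C'(\lambda)$ must have unique products when $\lambda$ is
small~\cite[Problem 11.40]{Kourovka}; see also~\cite[Remark 1.6]{Steenbock2}.
The answer is negative:

\begin{thm}
Let $0<\lambda\leq1/6$. For all large $k$, the presentation
\[
\langle t,u\mid utut^2\cdots ut^k,\ ut^{-1}ut^{-2}\cdots ut^{-k}\rangle
\]
satisfies $C'(\lambda)$ and defines a torsion-free group without the unique
product property.
\end{thm}

\begin{proof}
Consider the relators and their inverses as four cyclic words. Each of the
words $ut^ju$ and $u^{-1}t^ju^{-1}$ occurs in at most one position among them.
Hence a piece contains at most one letter $u^{\pm1}$ and has length at most
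$2k+1$. The relators have length $k(k+3)/2$, so $C'(\lambda)$ holds for large
$k$. They are not proper powers, so the group is
torsion-free~\cite[Theorem V.10.1]{LS}. The generators are non-trivial by
Greendlinger's lemma~\cite[Theorem V.4.4]{LS}. Now apply
Proposition~\ref{pro:criterion}.
\end{proof}

\section{Uniform pro-$p$ groups}
\label{uniform}

Let $p$ be a prime and let $\Z_p$ be the ring of $p$-adic integers. If $q>2$ is
a power of $p$, the kernel of $\SL(2,\Z_p)\to\SL(2,\Z/q)$ is a uniform pro-$p$
group of dimension three. Background on uniform groups can be found
in~\cite{DDMS}. The conjecture of Craig and Linnell fails for all these
kernels:

\begin{thm}
\label{thm:padic}
Every open subgroup of $\SL(2,\Z_p)$ contains a balanced pair of rational
matrices. In particular, it does not have the unique product property.
\end{thm}

Let $C(c)=\left(\begin{smallmatrix}0&1\\-1&c\end{smallmatrix}\right)$. The
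proof uses a computation that is familiar from frieze patterns~\cite{Coxeter}:

\begin{lem}
\label{lem:frieze}
Let $h_0,\dots,h_N\in\Q$ satisfy $h_0=h_N=0$, $h_1=1$, $h_{N-1}=-1$, and
$h_i\ne0$ for $0<i<N$. Put
\[
c_i=\frac{h_{i-1}+h_{i+1}}{h_i}\quad(0<i<N),\qquad
c_N=\sum_{i=1}^{N-2}\frac{1}{h_ih_{i+1}}.
\]
Then $C(c_N)\cdots C(c_1)=I$.
\end{lem}

\begin{proof}
The product maps $(y_0,y_1)$ to $(y_N,y_{N+1})$ for every solution of
$y_{i+1}=c_iy_i-y_{i-1}$. The sequence $h$ is a solution with $h_{N+1}=1$, so
$(0,1)$ is fixed.

Let $y$ be the solution with $(y_0,y_1)=(-1,0)$. Then
$h_iy_{i+1}-h_{i+1}y_i=1$ for all $i$. The case $i=N-1$ gives $y_N=-1$.
Dividing by $h_ih_{i+1}$ and summing over $1\leq i\leq N-2$ gives
$y_{N-1}=-c_N$. Hence $y_{N+1}=0$, and $(-1,0)$ is fixed as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Let $q>1$ be a power of $p$ such that the subgroup contains all elements
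congruent to $I$ modulo $q$, and let $N=8q^2$. We consider three sequences as
in Lemma~\ref{lem:frieze}.

The first has $h_i=i-N$ for $2\leq i\leq N$. It gives
\[
c_1=2-N,\qquad c_2=c_N=2+\frac{N}{2-N},\qquad c_i=2\quad(2<i<N).
\]
All these numbers lie in the open set $2+q^2\Z_p$. The second sequence is
\[
0,\,1,\,2,\,1,\,-1,\,-2,\,-1,\,-1,\dots,-1,\,0.
\]
It gives $c_i\in\{1,2,3\}$ for $i<N$ and $c_N=N-6$, so all $c_i$ are positive.
The third is obtained from the second by multiplying $h_i$ by $(-1)^{i-1}$.
This changes the sign of every $c_i$.

The $c_i$ are continuous functions of the non-zero variables
$h_2,\dots,h_{N-2}$, and $\Q$ is dense in $\R\times\Q_p$. Approximate the first
sequence in $\Q_p$ and, at the same time, the second or the third in $\R$. For
each $\eps=\pm1$ we obtain rational numbers $c_{\eps,i}\in2+q^2\Z_p$ of sign
$\eps$ such that
\begin{equation}
\label{eq:two}
C(c_{\eps,N})\cdots C(c_{\eps,1})=I.
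\end{equation}

Choose a rational number $c\in2+q^2\Z_p$ with $|c|<|c_{\eps,i}|$ for all $\eps$
and $i$. The differences $c_{\eps,i}-c$ generate a cyclic subgroup of $\Q$. Its
positive generator $\delta$ lies in $q^2\Z_p$. Put
\[
u=C(c),\qquad t=\begin{pmatrix}1&-\delta\\0&1\end{pmatrix}.
\]
Then $ut^n=C(c+n\delta)$, and so the relations~\eqref{eq:two} say that $(t,u)$
is balanced.

Finally, use the coordinates $z_0=y_0$ and $z_1=(y_1-y_0)/q$. In them $C(c')$
acts by
\[
(z_0,z_1)\mapsto\Bigl(z_0+qz_1,\ z_1+\frac{c'-2}{q}(z_0+qz_1)\Bigr).
\]
This map is congruent to $I$ modulo $q$ whenever $c'\in2+q^2\Z_p$. Hence in
these coordinates $u$ and $ut$ lie in the given subgroup.
\end{proof}

\begin{rem}
Uniform groups of dimension at most two are solvable, so they have unique
products by~\cite{CL}. Thus the dimension of our counterexamples is the least
possible.
\end{rem}

\section{Monoids of integer matrices}
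\label{monoids}

The proof of Theorem~\ref{thm:padic} introduces denominators that depend on
$q$. Over $\Z$ we will instead use Lemma~\ref{lem:monoid} together with the
following criterion:

\begin{pro}
\label{pro:group}
Let $n\geq3$, let $S$ be a submonoid of $\SL(n,\Z)$ and let $v\in\Z^n$ be
primitive. Assume that $Sv$ spans $\Q^n$ and that $gU_v(m)\subseteq S$ for some
$g\in S$ and $m\geq1$. Then $S$ is a subgroup of finite index of $\SL(n,\Z)$.
\end{pro}

We keep these hypotheses until the end of the section. Let $\Delta$ be the
group generated by $S$, and write $U_w=U_w(m)$. Then $U_w\subseteq\Delta$ for
all $w\in\Delta v$. A sequence $w_1,\dots,w_k$ in $\Delta v$ is called
\emph{admissible} if
\begin{equation}
\label{eq:admissible}
hU_{w_k}\cdots U_{w_1}\subseteq S
\end{equation}
for some $h\in S$. The empty sequence is admissible.

\begin{lem}
\label{lem:extend}
If~\eqref{eq:admissible} holds and $s\in S$, then $w_1,\dots,w_k,(sh)^{-1}v$ is
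admissible. In particular, every admissible sequence can be extended by a
vector outside any given proper subspace of $\Q^n$.
\end{lem}

\begin{proof}
Multiply~\eqref{eq:admissible} on the left by $gU_vs$ and use~\eqref{eq:U}.
This proves the first claim. The span of $S^{-1}v$ is invariant under $S^{-1}$,
hence under $\Delta$, and so it is $\Q^n$. Therefore the vectors $(sh)^{-1}v$,
$s\in S$, span $\Q^n$.
\end{proof}

\begin{lem}
\label{lem:transitive}
If $x\in\Delta v$, then $v\in Sx$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:extend} there is an admissible sequence $w_1,\dots,w_n$ such
that
\[
a=\det(x,w_1,\dots,w_{n-1})\ne0,\qquad D=\det(w_1,\dots,w_n)\ne0.
\]
The form $\det(\,\cdot\,,w_1,\dots,w_{n-1})$ vanishes on $w_1,\dots,w_{n-1}$.
It follows that $U_{w_{n-1}}\cdots U_{w_1}x$ contains the set
\[
X=x+ma(\Z w_1+\cdots+\Z w_{n-1}).
\]
In particular $X\subseteq\Delta v$. Choose $x'\in X$ with
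$c=\cont(x'\wedge w_n)\ne0$. Since $n\geq3$, the sequence can be extended by a
vector $w_{n+1}$ with
\[
b=\cont(x'\wedge w_n\wedge w_{n+1})\ne0.
\]
Let $h$ satisfy~\eqref{eq:admissible} for the extended sequence, and put
$K=(2abcDm)^2$.

A submonoid of a finite group is a subgroup, so $S$ and $\Delta$ have the same
image modulo $K$. Hence there is $s\in S$ such that the primitive vector
$z=(sh)^{-1}v$ is congruent to $x'$ modulo $K$. Since $K$ does not divide $b$,
we have $z\wedge w_n\wedge w_{n+1}\ne0$. Put $e=\cont(z\wedge w_{n+1})$ and
consider the vectors
\[
y=z+jKe\,w_{n+1}\in U_{w_{n+1}}z,\qquad j\in\Z.
\]

We claim that $j$ can be chosen so that $y\wedge w_n\not\equiv0$ modulo every
prime $\ell\nmid K$. For such a prime, $w_n$ and $w_{n+1}$ are independent
modulo $\ell$, because $\ell\nmid b$. If $\ell\mid e$, then modulo $\ell$ the
vector $y$ is a non-zero multiple of $w_{n+1}$, and every $j$ will do. If
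$\ell\nmid e$, at most one class of $j$ modulo $\ell$ must be avoided, and none
unless $\ell$ divides $\cont(z\wedge w_n\wedge w_{n+1})$. The claim follows
from the Chinese remainder theorem.

Each prime dividing $K$ occurs in $K$ to a higher power than in $c$. Since
$y\equiv x'$ modulo $K$, the claim gives $\cont(y\wedge w_n)=c$. Moreover,
\[
y-x'\in K\Z^n\subseteq(K/D)(\Z w_1+\cdots+\Z w_n),
\]
and $mac$ divides $K/D$. Thus $y\in x''+mc\,\Z w_n$ for some $x''\in X$. As
$x''\wedge w_n=y\wedge w_n$, formula~\eqref{eq:U} shows that
$y\in U_{w_n}x''$. Therefore
\[
v=shz\in shU_{w_{n+1}}U_{w_n}\cdots U_{w_1}x\subseteq Sx.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:group}]
Given $h\in S$ and $w\in\Delta v$, Lemma~\ref{lem:transitive} provides $s\in S$
with $shw=v$. By Lemma~\ref{lem:extend} and induction, every finite sequence in
$\Delta v$ is admissible.

Let $W$ be a matrix with columns $w_1,\dots,w_n\in\Delta v$ and determinant
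$D\ne0$. Since $DW^{-1}$ has integer entries, $WE_{ij}(a)W^{-1}\in U_{w_i}$ for
all $a\in mD\Z$. Conjugation by $W$ preserves the commensurability class of
$\SL(n,\Z)$. Hence, by Theorem~\ref{thm:BG}, some power
$(U_{w_n}\cdots U_{w_1})^r$ contains a normal subgroup $\Delta_0$ of
$\SL(n,\Z)$ of finite index $f$.

By admissibility, $h\Delta_0\subseteq S$ for some $h$. Thus
$\Delta_0=(h\Delta_0)^f\subseteq S$, and $s^{-1}=s^{f-1}s^{-f}\in S$ for every
$s\in S$.
\end{proof}

\section{Finding balanced pairs in $\SL(4,\Z)$}
\label{finding}

The goal of this section is our main result:

\begin{thm}
\label{thm:main}
Let $n\geq4$. Every subgroup of finite index of $\SL(n,\Z)$ contains a balanced
pair. In particular, no such subgroup has the unique product property.
\end{thm}

\begin{convention}
Throughout this section $q$ is a positive multiple of $6$, and $Q=q^4$.
\end{convention}

For a sequence $y=(y_i)$ we write
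\[
e_i(y)=y_{i+2}-4y_{i+1}+6y_i-4y_{i-1}+y_{i-2},\qquad
d_i(y)=2y_{i+1}+y_{i-1}.
\]
Given numbers $M$ and $k_i$, we consider the recurrence
\begin{equation}
\label{eq:rec}
e_i(y)=k_id_i(y)-My_i.
\end{equation}
It says that $A_M(k_i)$ maps $(y_{i-2},\dots,y_{i+1})$ to
$(y_{i-1},\dots,y_{i+2})$, where
\[
A_M(k)=\begin{pmatrix}
0&1&0&0\\
0&0&1&0\\
0&0&0&1\\
-1&4+k&-6-M&4+2k
\end{pmatrix}.
\]
This matrix has determinant one. Let $x_0,\dots,x_3$ be the coordinates of
$\R^4$, and put $v=(-1,0,0,0)$ and $\varphi(x)=x_1+2x_3$. Our candidates are
\begin{equation}
\label{eq:tu}
t=I+Q\,v\otimes\varphi,\qquad u=A_M(0),
\end{equation}
where $M$ is still to be determined. Note that $ut^j=A_M(jQ)$ for all $j\in\Z$.

\begin{lem}
\label{lem:conjugate}
If $Q\mid M$, then $\langle t,u\rangle$ is conjugate in $\GL(4,\Q)$ to a
subgroup of $\Gamma_4(q)$.
\end{lem}

\begin{proof}
Use the coordinates
\[
z_j=q^{-j}\sum_{i=0}^j(-1)^{j-i}\binom{j}{i}x_i,\qquad0\leq j\leq3.
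\]
Each $x_i$ is an integral combination of the $z_j$. The matrix $A_M(k)$ adds
$qz_{j+1}$ to $z_j$ for $j\leq2$, and it adds $q^{-3}(k\varphi(x)-Mx_2)$ to
$z_3$. If $Q$ divides $k$ and $M$, this map is congruent to $I$ modulo $q$.
\end{proof}

\subsection{Loops}

We look for elements of $S_\eps(t,u)$ that fix $v$. We first prescribe the
trajectory of $v$ and then solve for $M$.

\begin{defn}
A \emph{loop} of length $L$ is a sequence of integers $h_{-2},\dots,h_{L+2}$
that begins and ends with the block $(-1,0,0,0,1)$ and satisfies $d_i(h)\ne0$
for $0<i<L$. It is of \emph{type I} if none of $h_2,\dots,h_{L-2}$ is zero. It
is of \emph{type II} if exactly two of them are zero and these are consecutive.
\end{defn}

For a loop $h$ and $0<i<L$, we abbreviate $d_i=d_i(h)$ and $e_i=e_i(h)$, and we
put
\begin{equation}
\label{eq:k}
k_i=\frac{e_i+Mh_i}{d_i},\qquad\kappa_i=\frac{h_i}{d_i}.
\end{equation}
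Then $h$ satisfies~\eqref{eq:rec} for $0\leq i<L$, whatever the value of $k_0$.
Hence
\begin{equation}
\label{eq:g}
g_h=A_M(k_{L-1})\cdots A_M(k_1)A_M(k_0)
\end{equation}
fixes $v$. We record that
\begin{equation}
\label{eq:ends}
k_1=\frac{h_3-4}{2},\quad\kappa_2=\frac{1}{2h_3},\quad
k_{L-1}=-4-h_{L-3},\quad\kappa_{L-2}=-\frac{1}{h_{L-3}}.
\end{equation}

\begin{lem}
\label{lem:loops}
There exist four loops of even length, one for each type and each $\eps=\pm1$,
and infinitely many positive multiples $M$ of $Q$, with the following property.
In each of the four loops and for all $0<i<L$, the number $\eps k_i$ is a
positive multiple of $Q$, and $\eps\kappa_i>0$ whenever $h_i\ne0$.
\end{lem}

\begin{proof}
We first deal with the primes dividing $q$. Call a loop \emph{regular} if
$e_i/d_i\in Q\Z_\ell$ for all $0<i<L$ and all primes $\ell\mid q$. The sequence
$p_i=(i^3-i)/6$ satisfies $e_i(p)=0$ and $d_i(p)=i(i^2+i+2)/2$, which is
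non-zero for $i\ne0$. Let $N$ be a large power of $q$ and put
\[
h_i=p_i\quad(-2\leq i\leq2),\qquad h_i=p_{i-N}\quad(3\leq i\leq N+2).
\]
For $5\leq i<N$ we have $e_i=0$ and $d_i\ne0$. For $1\leq i\leq4$ and
$\ell\mid q$, the pair $(e_i,d_i)$ tends $\ell$-adically to $(0,d_i(p))$ as $N$
grows. We can therefore fix $N\geq36$ so that this is a regular loop. It is our
model for type I.

Next join two copies of this loop along a common block $(-1,0,0,0,1)$ in the
positions $N-2,\dots,N+2$. Replace this block by
\[
(4a-1,\,a,\,0,\,0,\,1),\qquad a=-\eps q^r.
\]
Then $e_N=0$ and $d_N=a$. At the other indices the regularity conditions hold
for large $r$, by continuity. This regular loop of length $2N$ is our model for
type II.

Again by continuity, there is a power $R$ of $q$ such that every loop congruent
modulo $R$ to one of the models is regular and satisfies $R/d_i\in Q\Z_\ell$
for all $0<i<L$ and $\ell\mid q$. For such a loop,
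\begin{equation}
\label{eq:local}
k_i\in Q\Z_\ell\quad\text{whenever $R\mid M$ and $\ell\mid q$.}
\end{equation}

We now change some entries of the four models within their classes modulo $R$.
The \emph{free} positions are $3\leq j\leq N-3$ for type I, and
$3\leq j\leq N-2$ and $N+3\leq j\leq2N-3$ for type II. All other entries are
kept. We treat the loops one after another. Within a loop we choose the free
entries in increasing order of $j$, except that those with $j\equiv3\pmod N$
come last. When choosing $h_j$ we require the following.
\begin{enumerate}
\item The sign of $h_j$ is $\eps^j$ if $j\equiv3,4\pmod N$, and $-\eps^j$
otherwise.
\item The absolute value of $h_j$ is more than ten times that of every entry
already determined.
\item Let $\Pi$ be the product of all non-zero entries and all numbers $d_i$
already determined in the four loops. If $h_{j-2}$ and $h_{j+2}$ are both
determined, include also the factor $4h_{j+2}-h_{j-2}$. Then no prime
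$\ell\nmid q$ dividing $\Pi$ divides $h_j$, or one of the numbers $d_{j\pm1}$
that becomes determined by this choice.
\end{enumerate}
Here $\Pi\ne0$ by the earlier instances of (2), since at least one of the
positions $j\pm2$ is free. Condition (3) concerns finitely many primes
$\ell\geq5$, and it excludes at most three classes of $h_j$ modulo each of
them. So the choice is possible.

By (2), the resulting sequences are loops of the required types. The indices
$0<i<L$ with $h_i=0$ are $1$ and $L-1$, together with $N$ and $N+1$ for type
II. At these indices $d_i\in\{2,-1,a\}$, so $d_i$ has no prime factor outside
$q$. For the remaining indices let $d_i'$ be the largest divisor of $d_i$ prime
to $q$. By (3) and the identity $2d_{j+1}-d_{j-1}=4h_{j+2}-h_{j-2}$, the
numbers $d_i'$ of all four loops are pairwise coprime, and each $d_i'$ is prime
to the corresponding $h_i$. Hence the linear system
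\[
M\equiv0\pmod R,\qquad h_iM\equiv-e_i\pmod{d_i'}
\]
has arbitrarily large solutions. By~\eqref{eq:local}, for these $M$ every $k_i$
lies in $Q\Z$.

It remains to check the signs. Let $0<i<L$ and $h_i\ne0$. The fixed non-zero
entries in this range are $1$ in positions congruent to $2$ modulo $N$, $-1$ in
position $L-2$, and, for type II, $a$ in position $N-1$. It follows from (1)
that each non-zero neighbour $h_{i\pm1}$ has the sign of $\eps h_i$, with two
exceptions: $h_{i+1}$ when $i\equiv4$, and $h_{i-1}$ when $i\equiv5\pmod N$. In
both cases the other neighbour was chosen later, and by (2) it determines the
sign of $d_i$. Thus $\eps\kappa_i>0$, and so $\eps k_i>0$ for large $M$.

If $h_i=0$, then $k_i$ is given by~\eqref{eq:ends} or by
\[
k_N=\frac{h_{N-2}-4a+1}{a},\qquad k_{N+1}=\frac{h_{N+3}-4+a}{2}.
\]
These numbers have sign $\eps$ by (1) and (2).
\end{proof}

\subsection{The action modulo $v$}

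From now on the four loops are fixed, $M$ runs through the values given by
Lemma~\ref{lem:loops}, and $k_0=\eps Q$. Then the matrix~\eqref{eq:g} belongs
to $S_\eps(t,u)$. It induces a map $\overline{g}_h\in\SL(3,\Z)$ on
$V=\R^4/\R v$, where we use the coordinates $(x_1,x_2,x_3)$.

\begin{lem}
\label{lem:limit}
Let $h$ be one of the four loops, and let $M\to\infty$.
\begin{enumerate}
\item There are $\nu\geq1$ and $\beta,\theta\in\R$ such that
$M^{-\nu}\overline{g}_h^{\,-1}$ converges to the map
$x\mapsto\beta x_1(1,\theta,0)$. Here $\beta>0$ for type I and $\beta<0$ for
type II.
\item If $h$ is of type I, then $\tr\overline{g}_h\to-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We work with polynomials in $M$ whose coefficients are linear forms in
$x\in V$, and we write $\approx$ for equality of leading terms.
By~\eqref{eq:k}, the polynomial $k_i$ has leading term $\kappa_iM$ if
$h_i\ne0$, and is constant otherwise.

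To prove (1), let $y$ be the solution of~\eqref{eq:rec} with
$(y_{L-2},\dots,y_{L+1})=(0,x_1,x_2,x_3)$. Then
$\overline{g}_h^{\,-1}x=(y_{-1},y_0,y_1)$, and
\[
y_{i-2}=(4+k_i)y_{i-1}-(6+M)y_i+(4+2k_i)y_{i+1}-y_{i+2}.
\]
The case $i=L-1$ gives $y_{L-3}\approx-Mx_1$. Suppose that $h_i\ne0$ and that
$y_{i-1}$ has larger degree than every $y_j$ with $j\geq i$. Then
$y_{i-2}\approx\kappa_iMy_{i-1}$, and the condition on degrees passes from $i$
to $i-1$. For type I this applies to $i=L-2,\dots,2$.

For type II the steps $i=N+1$ and $i=N$ are different. The first gives
$\deg y_{N-1}\leq\deg y_N$, and the second then gives $y_{N-2}\approx-My_N$. So
the condition on degrees holds again for $i=N-1$.

In both cases $y_0\approx cM^\nu x_1$ for some $\nu\geq1$, where
\[
c=\mp\prod_{0<i<L,\ h_i\ne0}\kappa_i
\]
with the upper sign for type I and the lower sign for type II. The product has
$L-3$ or $L-5$ factors, so it has sign $\eps$. Since $y_0\approx\kappa_2My_1$,
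the step $i=1$ and~\eqref{eq:ends} give
\[
y_{-1}\approx(4+k_1-\kappa_2^{-1})y_0=-(4+3k_1)y_0.
\]
Thus $\beta=-(4+3k_1)c$. As $\eps k_1\geq Q$, it has the asserted sign.

To prove (2), let $y$ be the solution with $(y_{-1},y_0,y_1)=x$ and with
$y_{-2}$ chosen so that $y_2=0$. Then $\overline{g}_hx=(y_{L-1},y_L,y_{L+1})$,
and
\[
y_{i+2}=(4+2k_i)y_{i+1}-(6+M)y_i+(4+k_i)y_{i-1}-y_{i-2}.
\]
As before, $y_3\approx-Mx_3$ and $y_{i+2}\approx2\kappa_iMy_{i+1}$ for
$2\leq i\leq L-2$. Hence $y_L\approx c'M^{L-2}x_3$, where $c'$ has sign
$-\eps$. The last step and~\eqref{eq:ends} give
\[
y_{L+1}\approx\Bigl(4+2k_{L-1}-\frac{1}{2\kappa_{L-2}}\Bigr)y_L
=\Bigl(2+\frac32k_{L-1}\Bigr)y_L.
\]
Therefore $M^{2-L}\tr\overline{g}_h$ converges to $(2+\frac32k_{L-1})c'$, which
is negative because $\eps k_{L-1}\geq Q$.
\end{proof}

The monoid $S_\eps(t,u)$ is generated using powers of $t$ of one sign only. The
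two types of loops together overcome this restriction:

\begin{lem}
\label{lem:coset}
Let $\eps=\pm1$. If $M$ is large enough, then $S_\eps(t,u)$ contains a left
coset of $U_v(m)$ for some $m\geq1$.
\end{lem}

\begin{proof}
Let $g$ and $f$ be the matrices~\eqref{eq:g} of the loops of type I and type II
for this $\eps$. The characteristic polynomial of $\overline{g}$ is
\[
F(X)=X^3+aX^2+bX-1,\qquad a=-\tr\overline{g},\quad b=\tr\overline{g}^{\,-1}.
\]
By Lemma~\ref{lem:limit}, $a$ and $b$ are positive for large $M$. Thus $F$ has
exactly one positive root $\lambda$. Any other root $\mu$ satisfies
\[
1=|\mu^3+a\mu^2+b\mu|<|\mu|^3+a|\mu|^2+b|\mu|,
\]
and so $|\mu|>\lambda$.

Modulo $Q$, the matrix $g$ is a power of the unipotent matrix $A_0(0)$. Hence
$F(-1)\equiv-8\not\equiv0\pmod Q$. Since also $F(1)>0$, the polynomial $F$ is
irreducible over $\Q$. In particular its roots are distinct, and the forms
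$\varphi\overline{g}^{\,j}$, $j\geq0$, span the dual of $V$.

We claim that for large $M$ no non-zero $x\in V$ satisfies
\begin{equation}
\label{eq:cone}
\varphi(\overline{f}^{\,-1}x)\geq0\quad\text{and}\quad
\varphi(\overline{g}^{\,j}x)\geq0\ \text{ for all $j\geq0$.}
\end{equation}
Suppose that $x$ does. Write $s_j=\varphi(\overline{g}^{\,j}x)$ as
$\sum_\mu c_\mu\mu^j$, where $\mu$ runs over the roots of $F$. Not all $c_\mu$
vanish. The series $\sum s_jz^j$ has non-negative coefficients, so by
Pringsheim's theorem its radius of convergence is one of its poles. The only
possible positive pole is $1/\lambda$, and the other possible poles have
smaller modulus. Hence $s_j=s_0\lambda^j$ with $s_0>0$. It follows that
$\overline{g}x=\lambda x$ and $\varphi(x)>0$.

Thus $x$ is an eigenvector of $\overline{g}^{\,-1}$ for its eigenvalue of
largest modulus. The limit map in Lemma~\ref{lem:limit}(1) has eigenvalues
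$\beta,0,0$. Hence this eigenvector, normalized by $\varphi(x)=1$, tends to
$(1,\theta,0)$ as $M\to\infty$. Now Lemma~\ref{lem:limit}(1), applied to $f$,
shows that $\varphi(\overline{f}^{\,-1}x)<0$ for large $M$. This proves the
claim.

Fix such an $M$. By compactness of the unit sphere of $V$, there is $J$ such
that the inequalities~\eqref{eq:cone} with $j\leq J$ already have no non-zero
solution. After composing with $\overline{f}$, this says that the integral
forms
\[
\varphi,\ \varphi f,\ \varphi gf,\ \dots,\ \varphi g^Jf
\]
lie in no closed half-space of the dual of $V$. So they span this dual and
satisfy a linear relation with positive integer coefficients. The additive
monoid they generate is therefore a subgroup of finite index in the group of
integral forms vanishing on $v$.

Since $g$ and $f$ fix $v$, for all integers $r,r_0,\dots,r_J\geq0$ we have
\[
t^{\eps r_J}g\cdots t^{\eps r_1}g\,t^{\eps r_0}f\,t^{\eps r}
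=g^Jf\Bigl(I+\eps Q\,v\otimes\Bigl(r\varphi+\sum_{j=0}^Jr_j\,\varphi g^jf\Bigr)\Bigr).
\]
The left-hand side lies in $S_\eps(t,u)$. Hence
$g^JfU_v(m)\subseteq S_\eps(t,u)$ for some $m\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By intersecting with a copy of $\SL(4,\Z)$, we may assume that $n=4$. By
Theorem~\ref{thm:CSP}, the subgroup contains $\Gamma_4(q)$ for some positive
multiple $q$ of $6$. Take $M$ as in Lemma~\ref{lem:loops}, so large that
Lemma~\ref{lem:coset} holds for both values of $\eps$. Define $t$ and $u$
by~\eqref{eq:tu}; both are non-trivial.

The images of $v$ under the non-negative powers of the companion matrix
$ut^\eps$ span $\Q^4$. By Proposition~\ref{pro:group}, both monoids
$S_\eps(t,u)$ are groups. So $(t,u)$ is balanced by Lemma~\ref{lem:monoid}, and
a conjugate pair lies in $\Gamma_4(q)$ by Lemma~\ref{lem:conjugate}. The last
assertion follows from Proposition~\ref{pro:criterion}.
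\end{proof}

The theorem extends to every group that contains a congruence subgroup of
$\SL(4,\Z)$:

\begin{cor}
Let $G$ be a group with a subgroup isomorphic to $\Gamma_4(q)$ for some
$q\geq1$. Then no subgroup of finite index of $G$ has the unique product
property. This applies to $\mathbf{Sp}(2n,\Z)$ and to $\SL(n,R)$, where
$n\geq4$ and $R$ is a commutative ring containing $\Z$.
\end{cor}

\begin{proof}
A subgroup of finite index of $G$ meets $\Gamma_4(q)$ in a subgroup of finite
index, to which Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} is false for $n=2$, since $\SL(2,\Z)$ is virtually free.
Our construction does not decide the case $n=3$. It also leaves open whether
congruence subgroups satisfy the unit conjecture.
\end{rem}

\end{document}
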